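\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Trk}{\operatorname{track}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Guth's Sponge Problem]
{Expanding Embeddings of Sets of Small Volume: A Solution to Guth's Sponge Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every bounded open set $U\subset\R^d$ admits a smooth length-increasing embedding into a ball of radius $C(d)|U|^{1/d}$. This answers Guth's sponge problem affirmatively in every dimension. The embedding is obtained by rescaling a map which stretches a given set $E$ by a factor $K$ in all directions and moves points by no more than $CK|E|^{1/d}$. Our construction starts from the volume stretching maps which Fischer and Kneuss introduced for the prescribed Jacobian inequality. We use maps of this kind to inflate an arbitrary family of disjoint balls by a factor $T$ while shortening lengths elsewhere by a factor of at most $C\sqrt{\log T}$, and we reduce general sets to families of balls by induction on the dimension.
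\end{abstract}
\maketitle

\section{Introduction}

The system of constraints
\begin{subequations}
\label{Sponge}
\begin{align}
\label{Expanding}
|\nabla\phi(x)\,\xi|&\geq|\xi| &&\text{for all }x\in U,\ \xi\in\R^d,
\\
|\phi(x)|&\leq R &&\text{for all }x\in U,
\end{align}
\end{subequations}
(for a bounded open set $U\subset\R^d$ and an embedding $\phi:U\rightarrow\R^d$) asks one to fit $U$ into a ball without shortening any curve in $U$. Embeddings with the property \eqref{Expanding} are called \emph{expanding}. As they do not decrease volume, \eqref{Sponge} can only be solved if $R\geq c(d)|U|^{1/d}$.

The \emph{sponge problem}, posed by Guth in his thesis \cite{GuthThesis} and in \cite{GuthWidth}, asks whether volume is the only obstruction: For which $d$ is there an $\epsilon>0$ such that every bounded open subset of $\R^d$ of volume less than $\epsilon$ has an expanding embedding into the unit ball? The name refers to a large cube which has been perforated until very little volume is left, and from which the water is to be squeezed out.

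For $d=1$ the answer is obviously positive, and long thin boxes in any dimension can be folded up (see \cite{GuthRectangles}). In the plane, Glynn-Adey \cite{GlynnAdey} proved a weaker version in which the ball is replaced by an infinite strip. Guth observed that a positive answer would imply the width-volume inequality, which he established in \cite{GuthWidth} by other means. The problem itself has remained open in every dimension $d\geq2$; see Problem~18 in the recent list of Petrunin \cite{Petrunin}.

More is known if volumes rather than lengths are to be increased. In their work on the prescribed Jacobian inequality, Fischer and Kneuss \cite{FischerKneuss} associate with a planar set $E$ of small measure a bi-Lipschitz map which has Jacobian at least $1+\tau$ on $E$, moves points by at most $C\tau|E|^{1/2}$, and shortens no vector by more than a constant factor. They treat $L^p$ data by composing such maps along superlevel sets. Their maps widen the Lipschitz strips provided by the covering theorem of Alberti, Cs\"ornyei, and Preiss \cite{ACP}. In higher dimensions, G\'asp\'ar \cite{Gaspar} has recently shown that convex functions provide a substitute for these strips, and has used this to solve Laczkovich's problem. These constructions stretch, in general, only one direction at each point. To satisfy \eqref{Expanding} one must also make a strip longer, and hence make it buckle.

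In this paper we prove the following, in every dimension $d$:
\begin{itemize}
\item The system \eqref{Sponge} has a smooth solution with $R=C(d)|U|^{1/d}$, see Theorem~\ref{SpongeTheorem}. No regularity of $\partial U$ is needed.
\item For $U$ contained in the unit cube, the inequality $|\nabla\phi(x)\,\xi|\geq w(x)|\xi|$ can be solved with $R=C\|w\|_{L^q}$ for any $q>d$, see Theorem~\ref{WeightedTheorem}. For $d\geq 2$ this fails when $q=d$.
\end{itemize}

Our strategy is modelled on \cite{FischerKneuss}. Both results are deduced from a stretching theorem (Theorem~\ref{StretchingTheorem}), which expands a set $E$ by a factor $K$ in all directions with a displacement of order $K|E|^{1/d}$. The first result follows by rescaling, and the second by iterating over superlevel sets. The stretching theorem is proved by induction on the dimension, using two operations.

The first operation, \emph{granulation} (Proposition~\ref{Granulation}), depends on a large but fixed number $M$. Let $q=d-\frac12$. We cover $E$ by cubes in which its density is at most of order $M^{-q}$, and whose total volume is at most of order $M^q|E|$. As in \cite{GuthWidth}, averaging yields hyperplanes near the faces of these cubes on which $E$ is equally sparse. Since $q>d-1$, the weighted result in dimension $d-1$ allows us to stretch $E$ by a factor of order $M$ along these hyperplanes. The rest of $E$ is then collected in disjoint balls, one in each cube.

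The second operation, \emph{inflation} (Proposition~\ref{Inflation}), enlarges disjoint balls by a factor $T$. Here the volume stretching maps enter. Once the volume of each ball has been multiplied by a large power of $T$, there is enough room to select widely separated points, one in the image of each ball. We show that the balls can be translated rigidly to these points at the price of shortening lengths between the balls by a factor of only $C\sqrt{\log T}$.

To stretch $E$ by $K$, we granulate it and stretch the union of the cubes by $K/\tau$, where $\tau$ is of order $M^{q/d}$. This is a problem of the same kind which needs only half as much room. Inflation supplies the missing factor $\tau$ on the balls. The part of $E$ outside the balls has already gained the factor $M$, which exceeds $C\tau\sqrt{\log\tau}$ because $q<d$. The recursion therefore closes with no loss in the constants.

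\smallskip

{\bf Notation.}
\begin{itemize}
\item $|E|$ is the Lebesgue measure of a set $E$, and $N_r(E):=\{x:\dist(x,E)\leq r\}$. For a matrix, $|\cdot|$ is the operator norm.
\item Balls and cubes are closed unless stated otherwise. A ball $B$ has center $x_B$ and radius $r_B>0$, and a cube $Q$ has center $x_Q$ and side length $\ell_Q$. Concentric dilates are written $\lambda B$ and $\lambda Q$. We set $B_Q:=B(x_Q,\ell_Q/4)$.
\item A \emph{packing} in an open set $\Omega$ is a family of pairwise disjoint balls contained in $\Omega$ which is locally finite in $\Omega$.
\item A \emph{homothety} of ratio $\lambda>0$ is a map $x\mapsto\lambda x+b$.
\item An \emph{embedding} is an injective $C^\infty$ map $f:\Omega\rightarrow\R^d$ with invertible derivative. Its \emph{compression} is the function $\kappa[f]:=|(\nabla f)^{-1}|$. Thus $f$ is expanding if and only if $\kappa[f]\leq1$.
\item For a function $w>0$ on $\Omega$ we set $f_*w:=(w\,\kappa[f])\circ f^{-1}$. If $w$ is a prescribed stretching factor, then $f_*w$ is the factor that remains to be achieved after $f$ has been applied. Note that $(g\circ f)_*w\leq g_*(f_*w)$.
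\item $C$ and $c$ are positive constants which may vary from line to line. They depend only on the dimension and on the parameters indicated in the statement at hand. Constants denoted by capital letters are at least $1$.
\end{itemize}

\section{Main results}

Our first theorem solves the sponge problem.

\begin{theorem}\label{SpongeTheorem}
For every $d\geq1$ there is a constant $C=C(d)$ such that every bounded open set $U\subset\R^d$ admits a smooth expanding embedding into a ball of radius $C|U|^{1/d}$.
\end{theorem}

The second theorem allows the stretching factor to vary.

\begin{theorem}\label{WeightedTheorem}
Let $q>d$, let $U\subset[-\frac12,\frac12]^d$ be open, and let $w:U\rightarrow(0,\infty)$ be bounded and continuous. Then there is an embedding $\phi$ of $U$ into a ball of radius $C(d,q)\|w\|_{L^q(U)}$ such that
\begin{align*}
|\nabla\phi(x)\,\xi|\geq w(x)|\xi|\quad\text{for all }x\in U,\ \xi\in\R^d.
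\end{align*}
\end{theorem}

\begin{remark}
For $d\geq2$ one cannot take $q=d$. On $U=\{|x|<\frac12\}$, the weights $w_j=\min\{j,(|x|\log\frac1{|x|})^{-1}\}$ are bounded in $L^d$. However, the distance from $\phi(0)$ to the complement of $\phi(U)$ is at least the integral of $w_j$ along a radius, which tends to infinity with $j$.
\end{remark}

Both theorems are consequences of a stretching result. For the induction on the dimension we need to connect the stretching map to the identity.

\begin{definition}
A \emph{deformation} of an open set $\Omega\subset\R^d$ is a smooth map $(x,t)\mapsto\phi_t(x)$ from $\Omega\times[0,1]$ to $\R^d$ such that $\phi_0=\id$ and every $\phi_t$ is an embedding. Its \emph{support} $\supp\phi$ is the closure in $\Omega$ of the set of points moved by some $\phi_t$. Its \emph{track} and its \emph{speed} are
\begin{align*}
\Trk\phi:=\bigcup_{0\leq t\leq1}\phi_t(\supp\phi)
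\quad\text{and}\quad
v[\phi_t]:=|(\nabla\phi_t)^{-1}\partial_t\phi_t|.
\end{align*}
We call $\phi$ an \emph{$(L,\rho)$-deformation} if $\kappa[\phi_t]\leq L$, $v[\phi_t]\leq L\rho$, and $|\phi_t-\id|\leq L\rho$ hold in $\Omega$ for all $t$.
\end{definition}

\begin{theorem}\label{StretchingTheorem}
Let $\epsilon>0$ and $K\geq1$. There are constants $C=C(d,\epsilon)$ and $L=L(d,\epsilon,K)$ for which the following holds. If $\Omega\subset\R^d$ is open, $E\subset\Omega$ is relatively closed, and $|E|<\rho^d$, then there is an $(L,\rho)$-deformation $\phi$ of $\Omega$ with
\begin{align}
\kappa[\phi_1]&\leq 1/K &&\text{on }E,\label{S.onE}\\
\kappa[\phi_1]&\leq CK^\epsilon &&\text{in }\Omega,\label{S.global}\\
|\phi_t-\id|&\leq CK\rho &&\text{in }\Omega\text{ for all }t,\label{S.displacement}
\end{align}
and
\begin{align}\label{S.track}
\Trk\phi\subset N_{CK\rho}(E),\qquad|\Trk\phi|\leq C(K\rho)^d.
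\end{align}
\end{theorem}

\begin{remark}
(i) The essential point is that $C$ is independent of $K$. The example of a ball shows that the powers of $K$ in \eqref{S.displacement} and \eqref{S.track} are optimal.

(ii) For $\Omega=\R^d$ the maps $\phi_t$ are proper, hence diffeomorphisms of $\R^d$. Take $E=N_1(X)$ with $X$ compact, and choose $K$ large. Then $\phi_1/K$ is isotopic to the identity, maps $X$ into a ball of radius $C|N_1(X)|^{1/d}$, and keeps points of $X$ at distance at least $1$ if they were so before. Thus an embedded complex which is thick in the combinatorial sense of Gromov and Guth \cite{GromovGuth} can be isotoped to a thick position inside a ball whose volume is comparable to that of its original $1$-neighborhood.
\end{remark}

We shall combine deformations in two ways. First, let $\phi$ be a deformation of $\Omega$ and $\psi$ a deformation of an open set containing $\phi_1(\Omega)$. By ``$\phi$ followed by $\psi$'' we mean the deformation which runs through the maps $\phi_t$ and then through the maps $\psi_t\circ\phi_1$, with time reparametrized so that it is stationary near the junction. Its track lies in $\Trk\phi\cup\Trk\psi$. An $(L,\rho)$-deformation followed by an $(L',\rho)$-deformation yields in this way a $(4LL',\rho)$-deformation. Second, deformations of $\Omega$ whose tracks are disjoint and whose supports are locally finite in $\Omega$ can be performed simultaneously. We also note that tracks are $\sigma$-compact, and that $\phi_t(x)\notin\Trk\phi$ implies $\phi_t=\id$ near $x$.

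In Section~\ref{SectionWeighted} we show that Theorem~\ref{StretchingTheorem} implies a weighted statement, Proposition~\ref{WeightedProposition}, in the same dimension. In Section~\ref{SectionStretching} we deduce Theorem~\ref{StretchingTheorem} in dimension $d$ from Proposition~\ref{WeightedProposition} in dimension $d-1$. Since the proposition is trivial in dimension $0$, both statements then hold in all dimensions.

\section{Expanding embeddings with a prescribed weight}\label{SectionWeighted}

Theorem~\ref{WeightedTheorem} is a special case of the next proposition. Its proof adapts the iteration over superlevel sets from \cite{FischerKneuss}, but we run through the levels from the highest to the lowest. We write $I_s:=[-s,s]^k$. For $k=0$, the space $\R^0=I_s$ is a point of measure one, and its trivial deformation has $\kappa=1$ and $v=0$ by convention.

\begin{proposition}\label{WeightedProposition}
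Let $k\geq0$, $q>k$, and $0<\delta\leq\frac14$. There is a constant $C=C(k,q,\delta)$ for which the following holds. Let $\Omega\subset\R^k$ be open, let $a,M>0$, and let $w:\Omega\rightarrow(0,M]$ be continuous with $\int_{\Omega\cap I_2}w^q\,dx\leq a^q$. Then there are a deformation $\psi$ of $\Omega$ and a Borel function $W:I_2\rightarrow[0,CM]$ with $\int_{I_2}W^q\,dx\leq Ca^q$ such that, for all $t$,
\begin{gather}
|\psi_t-\id|\leq\delta,\qquad\Trk\psi\subset I_{7/4}\cap N_\delta(\{w>a\}),\label{W.track}\\
w\,(\kappa[\psi_t]+v[\psi_t])\leq W\circ\psi_t\quad\text{on }\Omega\cap I_2,\label{W.cost}\\
w\,\kappa[\psi_1]\leq Ca\quad\text{on }\psi_1^{-1}(I_1).\label{W.end}
\end{gather}
\end{proposition}

\begin{proof}[Proof (assuming Theorem~\ref{StretchingTheorem} in dimension $k$ if $k\geq1$)]
By homogeneity we may take $a=1$. For $k=0$ we have $w\leq1$, and the trivial deformation works with $W=w$ (extended by zero). Let $k\geq1$.

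\smallskip
\textit{Step 1 (choice of the levels).}
Fix $\epsilon>0$ with $q(1-\epsilon)>k$, and let $C_1=C(k,\epsilon)$ be the constant of Theorem~\ref{StretchingTheorem}. Fix $K$ so large that $\nu:=C_1K^{\epsilon-1}$ satisfies
\begin{align}\label{ChoiceNu}
C_1K^k\nu^q\leq\tfrac14,
\end{align}
and let $L=L(k,\epsilon,K)$. For a constant $\lambda\geq2K$ to be fixed below, put $\lambda_j:=\lambda\nu^{-j}$, and let $J\geq0$ be minimal with $\lambda_J\geq M$. If $J=0$, the trivial deformation works again. Otherwise $\lambda_J\leq M/\nu$, and we define $\rho_J,\ldots,\rho_1>0$ by
\begin{align*}
\rho_j^k:=|\{x\in\Omega\cap I_2:w(x)\geq\lambda_j/K\}|+2^{-j}\lambda_j^{-q}+C_1K^k\sum_{j<i\leq J}\rho_i^k.
\end{align*}
The sum of those $\lambda_j^q$ for which $\lambda_j\leq Kw(x)$ is at most $2K^qw(x)^q$. Hence, by \eqref{ChoiceNu}, the quantity $\Sigma:=\sum_{j=1}^J\lambda_j^q\rho_j^k$ satisfies $\Sigma\leq2K^q+1+\Sigma/3$, so that
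\begin{align}\label{SumRho}
\sum_{j=1}^J\lambda_j^q\rho_j^k\leq5K^q.
\end{align}
In particular $\sum_j\rho_j\leq C(k,q)\lambda^{-q/k}$. We fix $\lambda=\lambda(k,q,\delta)$ so large that the numbers $b_j:=C_1K\rho_j$ have sum at most $\delta$. Put $s_J:=\frac74$ and $s_{j-1}:=s_j-2b_j$. Then $s_0>1$.

\smallskip
\textit{Step 2 (lowering the weight).}
Starting from $f_J:=\id$, we construct embeddings $f_j$ of $\Omega$ such that $w_j:=(f_j)_*w$ satisfies
\begin{align}\label{LevelBound}
w_j\leq\lambda_j\quad\text{on }f_j(\Omega)\cap I_{s_j}.
\end{align}
They will have the form $f_{j-1}=\phi^j_1\circ f_j$, where $\phi^j$ is a deformation whose track $Z_j$ has measure at most $C_1K^k\rho_j^k$.

Suppose that $f_j$ has been constructed for some $j\geq1$. The set
\begin{align*}
E_j:=\{y\in f_j(\Omega)\cap I_{s_j-b_j}:w_j(y)\geq\lambda_j/K\}
\end{align*}
is relatively closed in $f_j(\Omega)$. Outside the earlier tracks nothing has changed, so
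\begin{align}\label{EjInclusion}
E_j\subset\{x\in\Omega\cap I_2:w(x)\geq\lambda_j/K\}\cup\bigcup_{i>j}Z_i
\end{align}
and $|E_j|<\rho_j^k$. Let $\phi^j$ be the $(L,\rho_j)$-deformation of $f_j(\Omega)$ which Theorem~\ref{StretchingTheorem} assigns to $E_j$. It moves points by at most $b_j$, and $Z_j\subset N_{b_j}(E_j)\subset I_{s_j}$.

If $\phi^j_1(y)\in I_{s_{j-1}}$, then $y\in I_{s_j-b_j}$. If moreover $y\in E_j$, then \eqref{LevelBound} and \eqref{S.onE} give $w_{j-1}(\phi_1^j(y))\leq\lambda_j/K\leq\lambda_{j-1}$. If $y\notin E_j$, then \eqref{S.global} gives $w_{j-1}(\phi_1^j(y))\leq C_1K^\epsilon\lambda_j/K=\lambda_{j-1}$. This proves \eqref{LevelBound} for $j-1$.

\smallskip
\textit{Step 3 (conclusion).}
Let $\psi$ consist of $\phi^J,\ldots,\phi^1$ in this order. Since $\sum_j\rho_j\leq1$, we can give $\phi^j$ a time interval of length at least $\rho_j$, and reparametrize it with derivative at most $2/\rho_j$. Then \eqref{W.end} follows from \eqref{LevelBound} for $j=0$. By \eqref{EjInclusion} and induction, $Z_j$ lies within distance $b_j+\ldots+b_J$ of $\{w>1\}$, which yields \eqref{W.track}.

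Let $W$ be the maximum of $w$ (extended by zero) and the functions $3L\lambda_j\chi_{Z_j}$. The required bounds for $W$ follow from \eqref{SumRho} and $\lambda_J\leq M/\nu$. To check \eqref{W.cost} at a point $x$, let $t$ belong to the time interval of $\phi^j$ and put $y:=f_j(x)$. If $y\in\supp\phi^j$, then $y\in I_{s_j}$, the left-hand side is at most $w_j(y)(L+2L)\leq3L\lambda_j$, and $\psi_t(x)\in Z_j$. Otherwise $\psi_t(x)=y$, and the left-hand side equals $w_j(y)$. If the point has never been in a support, this value is $w(y)$. If $\phi^i$ is the most recent deformation whose support contained the point, this value is at most $L\lambda_i$, and $y\in Z_i$. In all cases \eqref{W.cost} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{WeightedTheorem}]
Apply Proposition~\ref{WeightedProposition} with $k=d$, $\Omega=U$, $\delta=\frac14$, and $a=\|w\|_{L^q(U)}$. Then $\psi_1(U)\subset I_1$, and by \eqref{W.end} the map $\phi:=Ca\,\psi_1$ has the required properties.
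\end{proof}

\section{Expanding embeddings of bounded open sets}

The sponge problem requires only one application of the stretching theorem.

\begin{proof}[Proof of Theorem~\ref{SpongeTheorem}]
We may assume $U\neq\emptyset$. Put $\rho:=2|U|^{1/d}$ and choose $K\geq1$ with $U\subset B(0,K\rho)$. Apply Theorem~\ref{StretchingTheorem} with $\epsilon=1$ and $\Omega=E=U$. By \eqref{S.onE}, the embedding $\phi_1/K$ is expanding. By \eqref{S.displacement}, its image lies in $B(0,(1+C)\rho)$, where $C$ depends only on $d$.
\end{proof}

\section{Stretching a given set in all directions}\label{SectionStretching}

Throughout this section we fix $d\geq1$, assume Proposition~\ref{WeightedProposition} for $k=d-1$, and set
\begin{align*}
q:=d-\tfrac12.
\end{align*}
In Section~\ref{SubReduction} we reduce Theorem~\ref{StretchingTheorem} to the two operations described in the introduction. Granulation is constructed in Sections~\ref{SubCutting} and \ref{SubGranulation}, and inflation in Sections~\ref{SubVolume} and \ref{SubInflation}. The elementary Lemmas~\ref{Whitney}--\ref{Gathering} are proved in the appendix.

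\subsection{Reduction to granulation and inflation}\label{SubReduction}

A \emph{configuration} $(\Omega,E,\B,\rho)$ consists of an open set $\Omega\subset\R^d$, a relatively closed set $E\subset\Omega$, a number $\rho>0$ with $|E|<\rho^d$, and a (possibly empty) packing $\B$ in $\Omega$ whose balls are contained in $E$. In the recursion, $\B$ records the balls which have to stay round so that they can be inflated later.

\begin{proposition}[Granulation]\label{Granulation}
There are constants $C_0\geq1$ and $0<c_0<1$, depending only on $d$, and for each $M\geq C_0$ a constant $L_0=L_0(d,M)$, for which the following holds. For every configuration $(\Omega,E,\B,\rho)$ there are an $(L_0,\rho)$-deformation $g$ of $\Omega$ and a configuration $(\Omega',E',\B',\rho')$ with $\rho'=C_0M^{q/d}\rho$ such that:
\begin{itemize}
\item[(i)] $\Omega\subset\Omega'$ and $E\cup\Trk g\subset E'\subset N_{\rho'}(E)$.
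\item[(ii)] For every $x\in E$, either $\kappa[g_1](x)\leq C_0/M$, or $g_1(x)\in\frac14B'$ for some $B'\in\B'$.
\item[(iii)] For every $B\in\B$, the restriction of $g_1$ to $\frac12B$ is a homothety of ratio $c_0$ with image in $\frac14B'$ for some $B'\in\B'$.
\end{itemize}
\end{proposition}

\begin{proposition}[Inflation]\label{Inflation}
Let $T\geq2$. There are constants $C=C(d)$ and $L_1=L_1(d,T)$ for which the following holds. Let $\B$ be a packing in an open set $\Omega\subset\R^d$ whose union $A$ satisfies $|A|<\rho^d$. Then there is an $(L_1,\rho)$-deformation $\iota$ of $\Omega$ such that $\iota_1$ is a homothety of ratio $T$ on $\frac12B$ for every $B\in\B$, and
\begin{align}\label{InflationBounds}
\kappa[\iota_1]\leq C\sqrt{\log T}\ \text{ in }\Omega,\qquad
\Trk\iota\subset N_{L_1\rho}(A),\qquad|\Trk\iota|\leq L_1\rho^d.
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{StretchingTheorem}]
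\textit{Step 1 (choice of the constants).}
For $M\geq C_0$ put
\begin{align*}
\tau:=2C_0M^{q/d},\qquad T:=\tau/c_0,\qquad\gamma:=\max\{1,C\sqrt{\log T}\},
\end{align*}
with $C$ as in \eqref{InflationBounds}. Since $q<d$, we can fix $M=M(d,\epsilon)$ so large that
\begin{align}\label{ChoiceM}
C_0\gamma\tau\leq M\quad\text{and}\quad\gamma\leq\tau^\epsilon.
\end{align}
This determines $L_0$ and $L_1$. Let $D:=2(1+L_0+L_1)$.

\smallskip
\textit{Step 2 (the recursion).}
We claim that for every integer $m\geq0$ there is a constant $L^{(m)}$, depending only on $d$, $\epsilon$, and $m$, such that every configuration $(\Omega,E,\B,\rho)$ admits an $(L^{(m)},\rho)$-deformation $\phi$ of $\Omega$ with the following properties, where $r:=\tau^m\rho$:
\begin{gather}
\phi_1\text{ is a homothety of ratio }\tau^m\text{ on }\tfrac12B\text{ for every }B\in\B,\label{R.balls}\\
\kappa[\phi_1]\leq L_0\tau^{-m}\ \text{ on }E,\qquad\kappa[\phi_1]\leq L_0^2\gamma^m\ \text{ in }\Omega,\label{R.kappa}\\
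|\phi_t-\id|\leq Dr,\qquad\Trk\phi\subset N_{Dr}(E),\qquad|\Trk\phi|\leq Dr^d.\label{R.size}
\end{gather}
For $m=0$ we take the trivial deformation. Let $m\geq1$, and let $g$ and $(\Omega',E',\B',\rho')$ be given by Proposition~\ref{Granulation}. The claim for $m-1$, applied to this new configuration, yields a deformation $\phi'$. Observe that
\begin{align}\label{HalfRoom}
\tau^{m-1}\rho'=r/2.
\end{align}
The sets $\phi'_1(\frac12B')$, $B'\in\B'$, are balls. They form a packing in $\phi_1'(\Omega')$ of total volume at most $\tau^{d(m-1)}|E'|<r^d$. Let $\iota$ be the $(L_1,r)$-deformation which Proposition~\ref{Inflation} assigns to this packing. We define $\phi$ as $g$ followed by $\phi'$ followed by $\iota$. The existence of $L^{(m)}$ is clear from the rule for combining deformations.

\smallskip
\textit{Step 2.1 (proof of \eqref{R.balls} and \eqref{R.kappa}).}
On each ball $\frac14B'$, the map $\iota_1\circ\phi_1'$ is a homothety of ratio $T\tau^{m-1}=\tau^m/c_0$. Together with Proposition~\ref{Granulation}(iii), this gives \eqref{R.balls}.

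Let $x\in E$. If $g_1(x)$ lies in some $\frac14B'$, then $\kappa[\phi_1](x)\leq L_0c_0\tau^{-m}$. Otherwise we use Proposition~\ref{Granulation}(ii), the inclusion $g_1(E)\subset E'$, and \eqref{ChoiceM} to get
\begin{align*}
\kappa[\phi_1](x)\leq\frac{C_0}{M}\cdot L_0\tau^{-(m-1)}\cdot\gamma\leq L_0\tau^{-m}.
\end{align*}
Now let $x\in\Omega$ be arbitrary. If $x\in\supp g$, then $g_1(x)\in E'$, and so $\kappa[\phi_1](x)\leq L_0\cdot L_0\cdot\gamma$. If $x\notin\supp g$, then $\kappa[\phi_1](x)\leq L_0^2\gamma^{m-1}\cdot\gamma$.

\smallskip
\textit{Step 2.2 (proof of \eqref{R.size}).}
By \eqref{HalfRoom}, the displacement is at most $L_0\rho+Dr/2+L_1r\leq Dr$. The track has measure at most $(\rho')^d+D(r/2)^d+L_1r^d\leq Dr^d$. Finally, the set $E'\cup\Trk\phi'$ contains $\Trk g$ and the balls $\phi_1'(\frac12B')$, and it lies within distance $\rho'+Dr/2$ of $E$. Hence $\Trk\phi$ lies within distance $\rho'+Dr/2+L_1r\leq Dr$ of $E$.

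\smallskip
\textit{Step 3 (conclusion).}
Given $K\geq1$, let $m\geq0$ be minimal with $\tau^m\geq L_0K$. Then $\tau^m\leq\tau L_0K$ and $\gamma^m\leq(\tau L_0K)^\epsilon$. The theorem follows from Step~2 with $\B=\emptyset$.
\end{proof}

\subsection{Cutting along a hyperplane}\label{SubCutting}

The next lemma reduces a weight to the size of its $L^q$ norm near a piece of a hyperplane, without spoiling regions where it already has that size. This is the only place where the induction hypothesis is used. We write points of $\R^d$ as $(x,y)\in\R^{d-1}\times\R$, and we put $I_s:=[-s,s]^{d-1}$ and $P:=[-3,3]^d$.

\begin{lemma}\label{Cutting}
Let $0<\eta\leq\frac1{10}$. There are constants $C_\eta\geq1$ and $0<c_\eta\leq\eta$, depending only on $d$ and $\eta$, for which the following holds. Let $\B$ be a packing in an open set $\Omega\subset\R^d$, let $a,M\geq1$, and let $w:\Omega\rightarrow[1,M]$ be continuous with $\int_{\Omega\cap P}w^q\leq a^q$. Then there is a $(C_\eta M,1)$-deformation $\phi$ of $\Omega$ with $\Trk\phi\subset P$ and $|\phi_t-\id|\leq\eta$ such that, with $\Omega':=\phi_1(\Omega)$ and $w':=(\phi_1)_*w$:
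\begin{itemize}
\item[(i)] $w'\leq C_\eta M$ and $\int_{\Omega'\cap P}(w')^q\leq C_\eta a^q$.
\item[(ii)] $w'\leq C_\eta a$ on $\Omega'\cap(I_1\times[-c_\eta,c_\eta])$.
\item[(iii)] If $z\in\Omega'$ and $w\leq a$ on $\Omega\cap B(z,\eta)$, then $w'(z)\leq4a$.
\item[(iv)] Every $B\in\B$ contains a ball of radius $r_B/4$ on which $|\nabla\phi_1-\Id|\leq\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
We thicken a good slice of $\Omega$ to a slab, and then run the deformation of Proposition~\ref{WeightedProposition} inside the slab.

\smallskip
\textit{Step 1 (choice of the slice).}
Let $h:=c\eta$ with a small constant $c=c(d)\leq\frac1{10}$. By Fubini's theorem there is a $y_0\in[-h,h]$ such that $\Omega_0:=\{x:(x,y_0)\in\Omega\}$ and $w_0:=w(\cdot,y_0)$ satisfy
\begin{align}\label{GoodSlice}
\int_{\Omega_0\cap I_3}w_0^q\,dx\leq a^q/h.
\end{align}
We shift the coordinate $y$ so that $y_0=0$. In the new coordinates $P$ still contains $I_3\times[-2,2]$, and (ii) holds with $c_\eta=h$ once the bound is proved on $I_1\times[-2h,2h]$.

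By Lemma~\ref{SmallFunction} there is a smooth function $e\geq0$ on $\R^{d-1}$ with $\{e>0\}=\Omega_0$, $e\leq h/M$, and $|\nabla e|\leq\frac1{10}$, such that for $x\in\Omega_0$ and $|y|\leq5e(x)$ we have
\begin{align}\label{ThinLayer}
(x,y)\in\Omega,\qquad w(x,y)\leq2w_0(x),\qquad|y|<r_B/2\ \text{ if }(x,y)\in B\in\B.
\end{align}
Indeed, since $w$ is continuous and $\B$ is locally finite, \eqref{ThinLayer} holds for all small $|y|$, uniformly for $x$ in a compact subset of $\Omega_0$.

\smallskip
\textit{Step 2 (opening the slice).}
Let $\alpha:\R\rightarrow\R$ be smooth, odd, and nondecreasing, with $\alpha(s)=s$ on $[0,3]$ and $\alpha=4$ on $[5,\infty)$. Let $0\leq\zeta\leq1$ be a cutoff function which equals $1$ near $I_2\times[-1,1]$ and is supported in the interior of $I_3\times[-2,2]$. Define $\omega_t(x,y):=(x,Y_t(x,y))$ by
\begin{align*}
Y_t(x,y):=y+th\,\zeta(x,y)\,\alpha\big(y/e(x)\big),
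\end{align*}
where $\alpha(y/0):=4\operatorname{sign}y$. This is smooth except at points with $e(x)=y=0$, and these do not belong to $\Omega$. Put $\mu:=th\zeta\alpha'(y/e)/e\geq0$, with $\mu:=0$ where $e=0$. For small $c$ we have
\begin{align*}
\tfrac12+\mu\leq\partial_yY_t\leq2+\mu,\qquad|\nabla_xY_t|\leq Ch+5|\nabla e|\mu\leq\partial_yY_t.
\end{align*}
Thus $Y_t$ is strictly increasing in $y$, with an upward jump or none at $y=0$ if $e(x)=0$. It follows that $\omega$ is a deformation of $\Omega$ with track in $I_3\times[-2,2]$, with $\kappa[\omega_t]\leq4$, and with $|\partial_t\omega_t|\leq4h$.

For $x\in I_2\cap\Omega_0$ and $|y|\leq3e(x)$ we have $Y_1=(1+h/e(x))y$. For $x\in I_2\setminus\Omega_0$ and $y\neq0$ we have $|Y_1|>4h$. Therefore
\begin{align*}
S:=\omega_1(\Omega)\cap(I_2\times[-3h,3h])=(\Omega_0\cap I_2)\times[-3h,3h],
\end{align*}
and near $S$ the inverse is $\omega_1^{-1}(x,Y)=(x,Ye(x)/(h+e(x)))$. Differentiating this formula, we obtain on $S$
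\begin{align}\label{SlabInverse}
|\nabla(\omega_1^{-1})\,(\xi,\sigma)|\leq(1+3|\nabla e|)|\xi|+\frac eh|\sigma|\leq2|\xi|+\frac{|\sigma|}M
\end{align}
for all $(\xi,\sigma)\in\R^{d-1}\times\R$.

\smallskip
\textit{Step 3 (stretching along the slice).}
Let $\psi$ and $W$ be given by Proposition~\ref{WeightedProposition} for $\Omega_0$ and $w_0$, with $\delta=h$ and with $h^{-1/q}a$ in place of $a$. Let $\beta:\R\rightarrow[0,1]$ be smooth, equal to $1$ on $[-2h,2h]$, and supported in $(-3h,3h)$, with $|\beta'|\leq C/h$. Set
\begin{align*}
\Psi_t(x,Y):=(\psi_{t\beta(Y)}(x),Y)\quad\text{on }S,
\end{align*}
and $\Psi_t:=\id$ on $\omega_1(\Omega)\setminus S$. By \eqref{W.track}, $\Psi_t$ is the identity near the boundary of the box $I_2\times[-3h,3h]$ and maps $S$ injectively into this box. At $(x,Y)\in S$, the matrix $(\nabla\Psi_t)^{-1}$ exists and sends $(\xi',\sigma)$ to a vector $(\xi,\sigma)$ with
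\begin{align}\label{ShearInverse}
|\xi|\leq\kappa[\psi_s](x)\,|\xi'|+|\beta'(Y)|\,v[\psi_s](x)\,|\sigma|,\qquad s=t\beta(Y).
\end{align}
Hence $\Psi$ is a deformation of $\omega_1(\Omega)$, and its speed at this point is at most $v[\psi_s](x)$.

Let $\phi$ be $\omega$ followed by $\Psi$. Its track lies in $P$, and it moves points by at most $5h\leq\eta$. Since $w_0\geq1$ and $W\leq C_\eta M$, the bounds \eqref{W.cost} and \eqref{ShearInverse} show that it is a $(C_\eta M,1)$-deformation.

\smallskip
\textit{Step 4 (the new weight).}
Let $(x,Y)\in S$ and $s=\beta(Y)$. At $\omega_1^{-1}(x,Y)$ we have $w\leq\min\{2w_0(x),M\}$ by \eqref{ThinLayer}. Combining \eqref{SlabInverse} and \eqref{ShearInverse}, we find
\begin{align}\label{SlabWeight}
w'(\psi_s(x),Y)\leq4w_0(x)\big(\kappa[\psi_s](x)+|\beta'(Y)|\,v[\psi_s](x)\big)+1.
\end{align}
For $|Y|\leq2h$ we have $s=1$ and $\beta'(Y)=0$, so (ii) follows from \eqref{W.end}.

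By \eqref{SlabWeight} and \eqref{W.cost}, we have $w'(x',Y)\leq C_\eta W(x')+1$ on $\Psi_1(S)$. This gives the bounds in (i) on $\Psi_1(S)$. On the rest of $\Omega'$ we have $w'\leq4w\circ\omega_1^{-1}$. The Jacobian of $\omega_1$ is at most $2+\mu$, where $\mu$ vanishes for $|y|>5e(x)$ and $\int\mu\,dy\leq8h$. By \eqref{ThinLayer} and \eqref{GoodSlice}, the rest of $\Omega'\cap P$ therefore contributes at most
\begin{align*}
4^q\int_{\Omega\cap P}w^q(2+\mu)\leq Ca^q+Ch\int_{\Omega_0\cap I_3}w_0^q\,dx\leq Ca^q
\end{align*}
to the integral. This proves (i).

For (iii), write $z=\phi_1(p)$ and $\omega_1(p)=(x,Y)$. If we had $(x,Y)\in S$ and $x\in\supp\psi$, then \eqref{W.track} would provide a point of $\{w>a\}$ within distance $6h\leq\eta$ of $z$, contrary to the assumption. Hence $\Psi_1=\id$ near $(x,Y)$, and $w'(z)\leq4w(p)\leq4a$.

For (iv), note that $B$ contains a ball of radius $r_B/4$ on which $|y|\geq r_B/2$. By \eqref{ThinLayer} we have $|y|>5e(x)$ on this ball. There $\phi_1(x,y)=(x,y\pm4h\zeta(x,y))$, so that $|\nabla\phi_1-\Id|\leq Ch\leq\eta$.
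\end{proof}

\subsection{Granulation}\label{SubGranulation}

\begin{proof}[Proof of Proposition~\ref{Granulation}]
\textit{Step 1 (the new configuration).}
Choose an open set $G\supset E$ with $|G|<\rho^d$. Let $O$ and $\W$ be given by Lemma~\ref{Whitney} with $\theta=M^{-q}$, and let $C_*$ be the constant in part (ii) of that lemma. Call a cube $Q\in\W$ \emph{active} if $3Q$ meets $E$, and put
\begin{align*}
\Omega':=\Omega\cup O,\qquad E':=\bigcup_{Q\text{ active}}10Q,\qquad\B':=\{B_Q:Q\text{ active}\}.
\end{align*}
By Lemma~\ref{Whitney}, the cubes which form $E'$ are locally finite in $\Omega'$. If $C_0$ is large, then $(\Omega',E',\B',\rho')$ is a configuration, $E\subset E'\subset N_{\rho'}(E)$, and
\begin{align}\label{SmallBalls}
r_B\leq\ell_Q/10\quad\text{whenever }B\in\B\text{ meets }9Q,\ Q\in\W.
\end{align}
Choose a continuous function $w:\Omega\rightarrow[1,M]$ with $w=M$ on $E$ and $w=1$ on $\Omega\setminus G$. Then
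\begin{align}\label{InitialIntegral}
\int_{\Omega\cap10Q}w^q\leq|10Q|+M^q|G\cap10Q|\leq C|Q|\quad\text{for all }Q\in\W.
\end{align}

\smallskip
\textit{Step 2 (cutting along all faces).}
Consider the pairs $(Q,F)$ in which $Q$ is active and $F$ is a $(d-1)$-dimensional face of $Q$. We divide them into $n=n(d)$ classes in such a way that, within a class, distinct pairs have disjoint cubes $10Q$. To each pair we attach coordinates with unit length $\ell_Q$ in which $F=I_{1/2}\times\{0\}$. The cube $P$ of Lemma~\ref{Cutting} then corresponds to a cube $P_{Q,F}\subset7Q$.

We treat the classes in $n$ successive rounds. Put $\delta_0:=\frac1{100}$ and
\begin{align*}
\eta_i:=\frac{\delta_{i-1}}{4C_*},\qquad\delta_i:=\min\{\delta_{i-1}/2,c_{\eta_i}\},
\end{align*}
so that $C_*\sum_i\eta_i\leq\frac1{200}$. We start with $f_0:=\id$, $\Omega_0:=\Omega$, and $w_0:=w$. In round $i$ we apply Lemma~\ref{Cutting} to $\Omega_{i-1}$ and $w_{i-1}$ with $\eta=\eta_i$, simultaneously in all cubes $P_{Q,F}$ of the $i$-th class. The remaining data for the lemma are specified below. This yields a deformation $\phi^i$ with track in $E'$, and we set
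\begin{align*}
f_i:=\phi^i_1\circ f_{i-1},\qquad\Omega_i:=f_i(\Omega)\subset\Omega',\qquad w_i:=\max\{1,(\phi_1^i)_*w_{i-1}\}.
\end{align*}
Thus $w_i\geq(f_i)_*w$. A point which ends round $i$ in $10Q$ has been moved in that round by at most $C_*\eta_i\ell_Q$. Consequently, for every $Q\in\W$,
\begin{align}\label{SmallMotion}
f_i(x)\in7Q\quad\Longrightarrow\quad|f_i(x)-x|\leq\ell_Q/200.
\end{align}
We claim that there are constants $a_i\geq1$, depending only on $d$, such that:
\begin{itemize}
\item[(a)] $w_i\leq a_iM$, and $\int_{\Omega_i\cap10Q}w_i^q\leq a_i^q|Q|$ for all $Q\in\W$.
\item[(b)] $w_i\leq a_i$ on $\Omega_i\cap N_{\delta_i\ell_Q}(F)$ for all pairs $(Q,F)$ in the first $i$ classes.
\item[(c)] For every $B\in\B$, the ball $\frac12B$ contains a ball $B^{(i)}$ of radius $16^{-i}r_B/2$ on which $|\nabla f_i-\Id|\leq2(\eta_1+\ldots+\eta_i)\leq\frac1{100}$.
\end{itemize}
For $i=0$ this follows from \eqref{InitialIntegral}. Assume the claim for $i-1$. If $B^{(i-1)}=B(p,s)$, then by (c) its image under $f_{i-1}$ contains $\widetilde B:=B(f_{i-1}(p),s/2)$. In round $i$ we use Lemma~\ref{Cutting} with the packing $\{\widetilde B:B\in\B\}$, with $a=a_{i-1}$, and with $a_{i-1}M$ in place of $M$.

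A cube $10Q$ meets boundedly many cubes $P_{Q',F'}$, all of size comparable to $Q$, and nothing changes outside these cubes. Hence (a) follows from Lemma~\ref{Cutting}(i).

For pairs in the $i$-th class, (b) follows from Lemma~\ref{Cutting}(ii). Let $(Q,F)$ belong to an earlier class, and let $z\in\Omega_i\cap N_{\delta_i\ell_Q}(F)$. If $z$ lies in a cube $P_{Q',F'}$ of the $i$-th class, then $B(z,\eta_i\ell_{Q'})\subset N_{\delta_{i-1}\ell_Q}(F)$, and Lemma~\ref{Cutting}(iii) gives $w_i(z)\leq4a_{i-1}$. Otherwise $w_i(z)=w_{i-1}(z)$. This proves (b).

If $\widetilde B$ meets a cube $P_{Q,F}$ of the $i$-th class, then $\widetilde B\subset10Q$ by \eqref{SmallMotion} and \eqref{SmallBalls}, so it meets no other cube of that class. In any case, by Lemma~\ref{Cutting}(iv), $\widetilde B$ contains a ball $B(f_{i-1}(p'),s/8)$ on which $|\nabla\phi^i_1-\Id|\leq\eta_i$. The ball $B^{(i)}:=B(p',s/16)$ lies in $B^{(i-1)}$ and is mapped into that ball by $f_{i-1}$. The chain rule now gives (c).

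\smallskip
\textit{Step 3 (keeping the balls round).}
Write $f:=f_n$. On each ball $B^{(n)}=B(p,s)$ we put
\begin{align*}
\tilde f_t(x):=f(x)+t\zeta(x)\big(f(p)+x-p-f(x)\big),
\end{align*}
where the cutoff function $0\leq\zeta\leq1$ equals $1$ on $\frac12B^{(n)}$, is supported in $\intr B^{(n)}$, and satisfies $|\nabla\zeta|\leq3/s$. Elsewhere we put $\tilde f_t:=f$. By (c) we have $|\nabla\tilde f_t-\Id|\leq\frac1{25}$ on $B^{(n)}$. So $\tilde f_t$ is injective on this ball, and as it agrees with $f$ near the boundary, it maps the ball onto $f(B^{(n)})$. Hence $\tilde f_t\circ f^{-1}$ is a $(C,\rho)$-deformation of $\Omega_n$ with track in $f(E)\subset E'$. The map $\tilde f_1$ is a translation on each $\frac12B^{(n)}$.

Applying Lemma~\ref{Moving} in every $B\in\B$, we also obtain a $(C,\rho)$-deformation $\sigma$ of $\Omega$ such that $\sigma_1$ maps each $\frac12B$ onto $\frac12B^{(n)}$ by a homothety of ratio $16^{-n}/2$. Its track lies in $E$, and it preserves both $\Omega$ and $E$.

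\smallskip
\textit{Step 4 (conclusion).}
Let $C_0\geq4a_n$. The part of $E$ which has not yet been stretched is
\begin{align*}
X:=\tilde f_1\big(\{x\in E:\kappa[\tilde f_1](x)\geq2a_n/M\}\big).
\end{align*}
This set is relatively closed in $\Omega_n$. It contains the sets $f(B^{(n)})$, because $\kappa[\tilde f_1]\geq\frac12$ on $B^{(n)}$. On these sets $w_n\geq M/2\geq2a_n$. At any other point $f(x)$ of $X$ we have $w_n\geq M\kappa[f](x)=M\kappa[\tilde f_1](x)\geq2a_n$. By (b), $X$ therefore meets no face of an active cube. On the other hand, $X\subset f(E)\subset O$, and by \eqref{SmallMotion} every cube of $\W$ which meets $f(E)$ is active. Thus $X$ lies in the union of the interiors of the active cubes.

We apply Lemma~\ref{Gathering} to $X\cap Q$ in every active cube $Q$. This yields a deformation $\Gamma$ of $\Omega_n$ with $\kappa[\Gamma_t]\leq C$, such that $\Gamma_1$ maps $X\cap Q$ into $\frac14B_Q$ by a homothety of ratio $c_1$.

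Let $g$ consist of $\sigma$, $\phi^1,\ldots,\phi^n$, $\tilde f_t\circ f^{-1}$, and $\Gamma$, in this order. Then $g_1=\Gamma_1\circ\tilde f_1\circ\sigma_1$. Since $\ell_Q\leq CM^{q/d}\rho$, this is an $(L_0,\rho)$-deformation for some $L_0=L_0(d,M)$. Its track lies in $E'$, which proves (i). If $x\in E$ and $\tilde f_1(\sigma_1(x))\in X$, then $g_1(x)$ lies in some $\frac14B_Q$. For all other $x\in E$ we have $\kappa[g_1](x)\leq Ca_n/M$. This proves (ii) for large $C_0$. Finally, the ball $\tilde f_1(\frac12B^{(n)})\subset X$ is connected and so lies in a single active cube. Hence (iii) holds with $c_0:=16^{-n}c_1/2$.
\end{proof}

\subsection{Stretching the volume of a given set}\label{SubVolume}

We next construct a vector field $V$ for which the maps $\id+\Lambda V$ play the role of the stretching maps of \cite{FischerKneuss}. The covering by strips is replaced by the following lemma. For compact sets, it is essentially contained in G\'asp\'ar's bound for the width of generalized strips \cite{Gaspar}. We give a short proof by optimal transport and the regularization of Lasry and Lions \cite{LasryLions}.

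\begin{lemma}\label{Potential}
For every bounded open set $G\subset\R^d$ there is a convex function $u\in C^{1,1}(\R^d)$ with $|\nabla u|\leq C|G|^{1/d}$ such that $0\leq\nabla^2u\leq\Id$ a.\,e.\ in $\R^d$ and $\Delta u\geq1$ a.\,e.\ in $G$.
\end{lemma}

\begin{proof}
We may assume $G\neq\emptyset$. Let $|B(0,R)|=|G|$. By Brenier's theorem \cite{Brenier}, there is a convex $R$-Lipschitz function $\varphi$ on $\R^d$ whose gradient transports Lebesgue measure on $G$ to Lebesgue measure on $B(0,R)$. By McCann's change of variables theorem \cite{McCann}, its Hessian in the sense of Alexandrov satisfies $\det\nabla^2\varphi=1$ a.\,e.\ in $G$. Define
\begin{gather*}
\varphi^+(y):=\max_z\big(\varphi(y+z)-\tfrac12|z|^2\big),\\
\pi_y(x):=\varphi^+(y)+\tfrac12|x-y|^2,\qquad u(x):=\min_y\pi_y(x).
\end{gather*}
The function $\varphi^+$ is convex and $R$-Lipschitz, and so is its infimal convolution $u$. Moreover $u-\frac12|x|^2$ is concave. Hence $u\in C^{1,1}$ with $0\leq\nabla^2u\leq\Id$. For every $y$ we have $\varphi\leq u\leq\pi_y$, and $\pi_y$ touches $\varphi$ at some point.

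Let $x\in G$ be a point at which $u$ and $\varphi$ have second order expansions and $\det\nabla^2\varphi(x)=1$. Choose $y$ with $u(x)=\pi_y(x)$, and $x'$ with $\varphi(x')=\pi_y(x')$. If $x'=x$, then $u-\varphi$ has a minimum at $x$, so that $\Delta u(x)\geq\Delta\varphi(x)\geq d$. If $x'\neq x$, then the nonnegative convex function $\pi_y-u$ vanishes at $x$ and $x'$, and hence on the segment between them. The second derivative of $u$ at $x$ in the direction of this segment is then equal to $1$, so that $\Delta u(x)\geq1$.
\end{proof}

\begin{lemma}\label{Field}
Let $E$ be relatively closed in an open set $\Omega\subset\R^d$, let $|E|<\rho^d$, and let $0<\delta<1$. Then there are a Lipschitz map $V:\R^d\rightarrow\R^d$ which is smooth in $\Omega$, and a Borel set $Z$ for which $Z\cap\Omega$ is relatively closed, such that:
\begin{itemize}
\item[(i)] $|V|\leq C\rho$, $V=0$ outside $Z$, $E\subset Z\subset N_{C\rho/\delta}(E)$, and $|Z|\leq C(\rho/\delta)^d$.
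\item[(ii)] At every point of $\Omega$, and at almost every point of $\R^d$, there is a symmetric matrix $S$ with $0\leq S\leq C\Id$ and $|\nabla V-S|\leq\delta$. At the points of $E$ one can in addition require $\tr S\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
\textit{Step 1 (a Lipschitz field).}
Choose an open set $G\supset E$ with $|G|<\rho^d$, and apply Lemma~\ref{Whitney} with $\theta=(c\delta)^d$. In this proof $Q$ runs over the cubes of $\W$ which meet $E$. Let $u_Q$ be given by Lemma~\ref{Potential} for $G\cap\intr2Q$, so that $|\nabla u_Q|\leq C\min\{\rho,\theta^{1/d}\ell_Q\}$. Let $0\leq\zeta_Q\leq1$ be a cutoff function which equals $1$ on $2Q$ and is supported in $3Q$, with $|\nabla\zeta_Q|\leq C/\ell_Q$. Put
\begin{align*}
V_0:=\sum_Q\zeta_Q\nabla u_Q,\qquad S_0:=\sum_Q\zeta_Q\nabla^2u_Q,\qquad Z:=\bigcup_Q4Q.
\end{align*}
The cubes $3Q$ have bounded overlap and finite total volume, so the first series converges uniformly and in $W^{1,1}$. We have $|V_0|\leq C\rho$ and, for small $c$,
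\begin{align*}
0\leq S_0\leq C\Id,\qquad|\nabla V_0-S_0|\leq C\theta^{1/d}\leq\delta/2\quad\text{a.\,e.}
\end{align*}
Moreover $\tr S_0\geq1$ a.\,e.\ in the open neighborhood $G':=G\cap\bigcup_Q\intr2Q$ of $E$. The properties of $Z$ follow from Lemma~\ref{Whitney}.

\smallskip
\textit{Step 2 (smoothing in $\Omega$).}
We proceed as in the Meyers--Serrin theorem. Let $(\vartheta_i)_{i\geq1}$ be a locally finite smooth partition of unity on $\Omega$ with compact supports, and put
\begin{align*}
V:=V_0+\sum_i\vartheta_i\,(\varrho_i*V_0-V_0),
\end{align*}
where $\varrho_i$ is a mollifier of radius $\epsilon_i$. We take $\epsilon_i$ so small that the $i$-th term has norm at most $2^{-i}\rho$ in $L^\infty$ and in $W^{1,1}$, and that $|\nabla\vartheta_i||\varrho_i*V_0-V_0|\leq2^{-i-1}\delta$. We also require that the $\epsilon_i$-neighborhood of $E\cap\supp\vartheta_i$ lie in $G'$, and that the $\epsilon_i$-neighborhood of $\supp\vartheta_i\setminus\intr Z$ miss all cubes $3Q$. This is possible because these two sets are compact and the cubes are locally finite in $\Omega$. Then (i) holds, and (ii) holds with $S=\sum_i\vartheta_i\,(\varrho_i*S_0)$ in $\Omega$ and with $S=S_0$ outside $\Omega$.
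\end{proof}

\subsection{Inflation}\label{SubInflation}

We first treat packings whose radii vary slowly. This is where a gain in volume is converted into a gain in all directions.

\begin{lemma}\label{SlowInflation}
Let $T$, $\Omega$, $\B$, $A$, and $\rho$ be as in Proposition~\ref{Inflation}, and let $b\geq1$. Call two balls $B,B'\in\B$ neighbors if $|x_B-x_{B'}|\leq10T\max\{r_B,r_{B'}\}$, and suppose that the radii of any two neighbors differ by a factor of at most $b$. Then there is an $(L_1,\rho)$-deformation $\iota$ of $\Omega$ which satisfies \eqref{InflationBounds} and for which $\iota_1$ is a homothety of ratio $T$ on every $\frac14B$. Here $C=C(d,b)$ and $L_1=L_1(d,b,T)$.
\end{lemma}

\begin{proof}
\textit{Step 1 (making room).}
Let $\Lambda:=C_2T^{2d}$ with a large constant $C_2=C_2(d,b)$, and let $\delta:=\Lambda^{-2}$. Take $V$ and $Z$ from Lemma~\ref{Field} with $E=A$, and put $\Phi_t:=\id+t\Lambda V$ for $0\leq t\leq1$. Since $\Lambda\delta\leq\frac12$, we have
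\begin{align*}
\langle\Phi_t(x)-\Phi_t(x'),x-x'\rangle\geq\tfrac12|x-x'|^2\quad\text{for all }x,x'\in\R^d.
\end{align*}
So $\Phi_t$ is a homeomorphism of $\R^d$ with a $2$-Lipschitz inverse. On $A$ we have
\begin{align}\label{VolumeGain}
\det\nabla\Phi_1\geq2^{-d}\det(\Id+\Lambda S)\geq2^{-d}\Lambda.
\end{align}

\smallskip
\textit{Step 2 (choice of the new positions).}
We claim that there are points $y_B\in\frac14B$ with
\begin{align}\label{Separation}
|\Phi_1(y_B)-\Phi_1(y_{B'})|>4T\max\{r_B,r_{B'}\}\quad\text{for }B\neq B'.
\end{align}
For balls which are not neighbors this is automatic, as $\Phi_1^{-1}$ is $2$-Lipschitz. We enumerate $\B$ and choose the points one at a time. Since the balls are disjoint, each $B$ has at most $CT^d$ neighbors. Each neighbor already treated forbids a set of volume at most $CT^dr_B^d$ for $\Phi_1(y_B)$. By \eqref{VolumeGain}, the set $\Phi_1(\frac14B)$ has volume at least $c\Lambda r_B^d$. For large $C_2$ an admissible point remains.

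\smallskip
\textit{Step 3 (translating the balls).}
Fix a smooth nondecreasing function $\beta$ with $\beta=0$ on $[0,\frac12]$ and $\beta=1$ on $[\frac23,\infty)$, and put
\begin{align*}
s:=\delta\big((1+1/\delta)^\beta-1\big).
\end{align*}
Then $s=0$ on $[0,\frac12]$, $s=1$ on $[\frac23,\infty)$, and $0\leq s'\leq C(s+\delta)\log\Lambda$. Define
\begin{align*}
\sigma(x):=y_B+s\big(|x-y_B|/r_B\big)(x-y_B)\quad\text{for }x\in B\in\B,
\end{align*}
and $\sigma:=\id$ outside $A$. The map $\sigma$ sends each $B$ into itself, equals the identity near $\partial B$, and equals $y_B$ on $\frac14B$. In particular it is smooth in $\Omega$. We set
\begin{align*}
\phi_t:=\id+t\Lambda\,V\circ\sigma.
\end{align*}
On $\frac14B$, the map $\phi_1$ is the translation by $\Lambda V(y_B)$.

\smallskip
\textit{Step 3.1 (the compression of $\phi_t$).}
In $B$, the matrix $\nabla\sigma$ is symmetric. With $r=|x-y_B|/r_B$, its tangential eigenvalues are $s(r)$ and its radial eigenvalue is $s(r)+rs'(r)$. Hence, everywhere in $\Omega$, the matrix $H:=\nabla\sigma+\delta\Id$ is positive definite and satisfies
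\begin{align*}
|H|\,|H^{-1}|\leq m\quad\text{and}\quad|H|\leq2m,\qquad\text{where }m:=C\log\Lambda.
\end{align*}
Let $S$ be the matrix of Lemma~\ref{Field} at the point $\sigma(x)$. Then
\begin{align*}
|\nabla\phi_t-(\Id+t\Lambda SH)|\leq\Lambda\big(|\nabla V\circ\sigma-S|\,|\nabla\sigma|+\delta|S|\big)\leq Cm/\Lambda.
\end{align*}
In the factorization
\begin{align*}
\Id+t\Lambda SH=H^{-1/2}\big(\Id+t\Lambda H^{1/2}SH^{1/2}\big)H^{1/2},
\end{align*}
the middle factor is symmetric and at least $\Id$. Therefore $|(\Id+t\Lambda SH)^{-1}|\leq\sqrt m$. For large $C_2$ we have $Cm^{3/2}/\Lambda\leq\frac12$. It follows that $\nabla\phi_t$ is invertible and
\begin{align}\label{LogLoss}
|(\nabla\phi_t)^{-1}|\leq2\sqrt m\leq C\sqrt{\log T}\quad\text{in }\Omega.
\end{align}
By continuity in $t$, the Jacobian of $\phi_t$ is positive.

\smallskip
\textit{Step 3.2 (injectivity of $\phi_t$).}
Outside $A$ and near each $\partial B$ we have $\phi_t=\Phi_t$. So $\phi_t$ and $\Phi_t$ have the same degree on $B$. As the Jacobian is positive, every point of $\Phi_t(\intr B)$ has exactly one preimage in $B$ under $\phi_t$, and the points outside $\Phi_t(B)$ have none. Since $\phi_t(\intr B)$ is open, $\phi_t$ maps $B$ bijectively onto $\Phi_t(B)$. Thus $\phi_t$ is a bijection of $\R^d$ which fixes all points outside $Z$. Its restriction to $\Omega$ defines a deformation with track in $Z$ and with $|\partial_t\phi_t|\leq C\Lambda\rho$.

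\smallskip
\textit{Step 4 (enlarging the balls).}
The point $z_B:=\phi_1(x_B)$ is within distance $r_B/4$ of $\Phi_1(y_B)$. By \eqref{Separation}, the balls $B(z_B,Tr_B)$ are disjoint. They are locally finite in $\phi_1(\Omega)$, because their centers do not accumulate there and only finitely many radii exceed any given positive number.

Choose a smooth function $p$ on $[0,T]$ with $p(r)=Tr$ for $r\leq\frac14$, with $p(r)=r$ near $r=T$, and with $p'\geq\frac12$. In $B(z_B,Tr_B)$ we perform the radial deformation
\begin{align*}
z_B+r\,r_B\,\xi\longmapsto z_B+\big((1-t)r+tp(r)\big)r_B\,\xi\qquad(|\xi|=1).
\end{align*}
It has compression at most $2$, and its time derivative is at most $Tr_B\leq CT\rho$. For $t=1$ it is a homothety of ratio $T$ on $\phi_1(\frac14B)$. Let $\iota$ be $\phi$ followed by these radial deformations. Its track lies in $Z\cup\bigcup_BB(z_B,Tr_B)$. All required bounds now follow from \eqref{LogLoss} and Lemma~\ref{Field}(i).
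\end{proof}

For a general packing, we first collect the balls in larger ones whose radii vary slowly. The volume wasted in this way affects only the constant $L_1$.

\begin{proof}[Proof of Proposition~\ref{Inflation}]
\textit{Step 1 (cells).}
Let $c_1=1/(8\sqrt d)$ as in Lemma~\ref{Gathering}, and put $T':=T/(2c_1^2)$ and $n:=\lceil10T'\rceil$. Choose an open set $G\supset A$ with $|G|<\rho^d$, apply Lemma~\ref{Whitney}, and divide each $Q\in\W$ into $n^d$ equal cubes, which we call cells. By Lemma~\ref{Whitney}(v) we can fix $\theta=\theta(d,T)$ so small that $r_B\leq\ell_R$ whenever $B\in\B$ meets a cell $R$.

For $B\in\B$, choose a cell $R\ni x_B$. The set $\frac12B\cap R$ contains a cube of side length $r_B/(2\sqrt d)$ with a vertex at $x_B$. Hence there is a ball $B^*\subset\frac12B\cap\intr R$ of radius $c_1r_B$. Let $\mathcal R$ be the family of all chosen cells. It is locally finite in $\Omega':=\Omega\cup O$.

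\smallskip
\textit{Step 2 (collecting the balls).}
Using Lemma~\ref{Moving} in every $B$, we first map $\frac12B$ onto $B^*$ by a homothety of ratio $2c_1$. This preserves $\Omega$. In every $R\in\mathcal R$ we then apply Lemma~\ref{Gathering} to the union of the balls $B^*\subset R$, which is relatively closed in $\Omega$. Together, these two deformations have compression at most $C(d)$, and their track lies in $A\cup\bigcup_{R\in\mathcal R}R\subset O$. They map every $\frac12B$ into some $\frac14B_R$ by a homothety of ratio $2c_1^2$.

\smallskip
\textit{Step 3 (conclusion).}
The balls $B_R$, $R\in\mathcal R$, form a packing in $\Omega'$. Suppose that $B_R$ and $B_{R'}$ are neighbors with respect to $T'$, where $R\subset Q$, $R'\subset Q'$, and $\ell_R\geq\ell_{R'}$. Then $|x_R-x_{R'}|\leq n\ell_R=\ell_Q$. So $Q'$ meets $3Q$, and $\ell_R\leq C_*\ell_{R'}$ by Lemma~\ref{Whitney}(ii).

We may therefore apply Lemma~\ref{SlowInflation} to this packing with $b=C_*$, with $T'$ in place of $T$, and with $C\theta^{-1/d}\rho$ in place of $\rho$. Let $\iota$ be the deformation of Step~2 followed by the resulting one. On every $\frac12B$, the map $\iota_1$ is a homothety of ratio $2c_1^2T'=T$. Moreover $\kappa[\iota_1]\leq C\sqrt{\log T'}\leq C\sqrt{\log T}$ with $C=C(d)$. The bounds involving $L_1$ follow because $|O|\leq C\rho^d/\theta$, and because every cell of $\mathcal R$ meets $A$ and has side length at most $C\theta^{-1/d}\rho$.
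\end{proof}

\begin{appendix}
\section{Whitney cubes and two elementary deformations}

We collect here the auxiliary facts needed in Section~\ref{SectionStretching}.

\begin{lemma}\label{Whitney}
Let $G\subset\R^d$ be open with $|G|<\rho^d$, and let $0<\theta<1$. There are an open set $O\supset G$ and a family $\W$ of dyadic cubes with disjoint interiors and union $O$ such that, for all $Q\in\W$:
\begin{itemize}
\item[(i)] $10Q\subset O$, $|O|\leq C\rho^d/\theta$, and $\ell_Q\leq C\theta^{-1/d}\rho$.
\item[(ii)] There are at most $C_*=C_*(d)$ cubes $Q'\in\W$ for which $10Q'$ meets $10Q$, and each of them satisfies $\ell_Q/C_*\leq\ell_{Q'}\leq C_*\ell_Q$.
\item[(iii)] $|G\cap10Q|\leq C\theta|Q|$.
\item[(iv)] If $E\subset G$ is a relatively closed subset of an open set $\Omega$, then the cubes $10Q$ which meet $E$ form a locally finite family in $\Omega\cup O$.
\item[(v)] If $\theta\leq c$, then every ball $B\subset G$ which meets $9Q$ satisfies $r_B\leq C\theta^{1/d}\ell_Q$.
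\end{itemize}
\end{lemma}

\begin{proof}
Let $O$ be the union of all open balls in which $G$ has density greater than $\theta$. The Hardy--Littlewood maximal inequality gives $|O|\leq C|G|/\theta$. Let $\W$ consist of the maximal dyadic cubes $Q$ with $\dist(Q,\R^d\setminus O)\geq10\sqrt d\,\ell_Q$. On $10Q$, the distance to $\R^d\setminus O$ lies between $\ell_Q$ and $C\ell_Q$. This gives (i) and (ii), and it shows that the cubes $10Q$ are locally finite in $O$. It also shows that $10Q$ lies in an open ball of radius $C\ell_Q$ which is not contained in $O$. This gives (iii).

A point $x\in\Omega\setminus O$ has positive distance from $E$. A cube $10Q$ which meets $B(x,s)$ lies in $B(x,Cs)$, so it misses $E$ if $s$ is small. This proves (iv). Finally, if $B$ meets $9Q$, then $B\cap10Q$ contains a ball of radius $\min\{r_B,\ell_Q/4\}$. Hence (v) follows from (iii).
\end{proof}

\begin{lemma}\label{SmallFunction}
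Let $\Omega\subset\R^k$ be open, and let $\omega:\Omega\rightarrow(0,\infty)$ be locally bounded away from zero. Then there is a smooth function $e\geq0$ on $\R^k$ with $\{e>0\}=\Omega$ and $e+|\nabla e|\leq\omega$ in $\Omega$.
\end{lemma}

\begin{proof}
Take $e=\sum_i\epsilon_i\vartheta_i$, where $(\vartheta_i)$ is a smooth partition of unity on $\Omega$ with compact supports, and where the numbers $\epsilon_i>0$ decrease sufficiently fast.
\end{proof}

\begin{lemma}\label{Moving}
Let $B$ be a ball, and let $B^*\subset\frac12B$ be a ball of radius $\lambda r_B$ with $\lambda<\frac12$. Then there is a $(C(d,\lambda),r_B)$-deformation of $\R^d$, consisting of diffeomorphisms and with track in $\intr B$, whose final map takes $\frac12B$ onto $B^*$ by a homothety.
\end{lemma}

\begin{proof}
The homothety in question has ratio $2\lambda$ and a fixed point $p\in\frac12B$. Take the flow of the vector field $\log(2\lambda)\,\zeta(x)(x-p)$. Here $\zeta$ is a cutoff function which equals $1$ on $\frac12B$, is supported in $\intr B$, and satisfies $|\nabla\zeta|\leq C/r_B$.
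\end{proof}

In the last lemma, the set $X$ may accumulate at points of $\partial Q$ outside $\Omega$.

\begin{lemma}\label{Gathering}
Let $Q$ be a cube, let $\Omega\subset\R^d$ be open, and let $X\subset\Omega\cap\intr Q$ be relatively closed in $\Omega$. Then there is a $(C,\ell_Q)$-deformation $\Gamma$ of $\Omega$ with track in $\intr Q$ such that $\Gamma_1$ agrees on $X$ with the homothety of center $x_Q$ and ratio $c_1:=1/(8\sqrt d)$. In particular $\Gamma_1(X)\subset\frac14B_Q$.
\end{lemma}

\begin{proof}
We may assume $Q=[-1,1]^d$. In $\intr Q$, the function
\begin{align*}
h(x):=\Big(\sum_{i=1}^d\Big(\frac1{1-x_i}+\frac1{1+x_i}\Big)\Big)^{-1}
\end{align*}
is smooth, positive, and $1$-Lipschitz, and it tends to zero at $\partial Q$. Being a multiple of a harmonic mean of affine functions, it is concave. Hence $-x\cdot\nabla h(x)\geq h(0)-h(x)=\frac1{2d}-h(x)$.

By Lemma~\ref{SmallFunction} there is a smooth $e\geq0$ with $\{e>0\}=\Omega$, with $e+|\nabla e|\leq1/(16d^2)$, and with $2e\leq h$ on $X$. Let $\beta$ be smooth and nondecreasing, with $\beta=0$ on $[0,1]$ and $\beta=1$ on $[2,\infty]$. In $\intr Q$ we define the smooth maps
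\begin{align*}
\lambda_t:=1-t(1-c_1)\,\beta(h/e),\qquad\Gamma_t(x):=\lambda_t(x)\,x.
\end{align*}
Then $\lambda_1=c_1$ on $X$, and $\lambda_t=1$ near every point of $\Omega\cap\partial Q$. So $\Gamma_t$ extends smoothly by the identity to the rest of $\Omega$.

Where $\nabla\lambda_t\neq0$ we have $h\leq2e$. There $\nabla\lambda_t=\mu\,\xi$ with $\mu>0$ and $\xi:=-\nabla h+(h/e)\nabla e$, and this vector satisfies $|\xi|\leq2$ and $x\cdot\xi\geq\frac1{4d}$. Thus $\lambda_t$ is nondecreasing along rays from the origin, and $\Gamma_t$ maps $\intr Q$ injectively into itself. Moreover
\begin{align*}
(\nabla\Gamma_t)^{-1}=\frac1{\lambda_t}\Big(\Id-\frac{\mu\,x\otimes\xi}{\lambda_t+\mu\,x\cdot\xi}\Big),
\end{align*}
where the second term is absent if $\nabla\lambda_t=0$. Hence $\kappa[\Gamma_t]\leq C$. Since $|\partial_t\Gamma_t|\leq\sqrt d$, the lemma follows.
\end{proof}
\end{appendix}

\begin{thebibliography}{99}

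\bibitem{ACP}
G.~Alberti, M.~Cs\"ornyei, and D.~Preiss.
\newblock Structure of null sets in the plane and applications.
\newblock In \emph{European Congress of Mathematics}, pages 3--22. Eur. Math. Soc., Z\"urich, 2005.

\bibitem{Brenier}
Y.~Brenier.
\newblock Polar factorization and monotone rearrangement of vector-valued functions.
\newblock \emph{Comm. Pure Appl. Math.}, 44:375--417, 1991.

\bibitem{FischerKneuss}
J.~Fischer and O.~Kneuss.
\newblock Bi-Sobolev solutions to the prescribed Jacobian inequality in the plane with $L^p$ data.
\newblock arXiv preprint, 2014.

\bibitem{Gaspar}
A.~G\'asp\'ar.
\newblock Solution of Laczkovich's Lipschitz mapping problem.
\newblock arXiv:2610.38834, 2026.

\bibitem{GlynnAdey}
P.~Glynn-Adey.
\newblock \emph{Width, Ricci curvature, and bisecting surfaces}.
\newblock PhD thesis, University of Toronto, 2016.

\bibitem{GromovGuth}
M.~Gromov and L.~Guth.
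\newblock Generalizations of the Kolmogorov--Barzdin embedding estimates.
\newblock \emph{Duke Math. J.}, 161:2549--2603, 2012.

\bibitem{GuthThesis}
L.~Guth.
\newblock \emph{Area-contracting maps between rectangles}.
\newblock PhD thesis, Massachusetts Institute of Technology, 2005.

\bibitem{GuthRectangles}
L.~Guth.
\newblock Area-expanding embeddings of rectangles.
\newblock arXiv:0710.0403, 2007.

\bibitem{GuthWidth}
L.~Guth.
\newblock The width-volume inequality.
\newblock \emph{Geom. Funct. Anal.}, 17:1139--1179, 2007.

\bibitem{LasryLions}
J.-M. Lasry and P.-L. Lions.
\newblock A remark on regularization in Hilbert spaces.
\newblock \emph{Israel J. Math.}, 55:257--266, 1986.

\bibitem{McCann}
R.~J. McCann.
\newblock A convexity principle for interacting gases.
\newblock \emph{Adv. Math.}, 128:153--179, 1997.

\bibitem{Petrunin}
A.~Petrunin.
\newblock A gallery of open problems in geometry that keep me puzzled and amused.
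\newblock arXiv:2510.11908, 2025.

\end{thebibliography}

\end{document}
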